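\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sS}{\mathcal{S}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Chord-arc surfaces with small constant need not have bi-Lipschitz parameterizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\geq 2$ we construct a domain in $\R^{d+1}$ whose boundary is a chord-arc surface with arbitrarily small, and even vanishing, constant, yet has no bi-Lipschitz parameterization by $\R^d$. This gives a negative answer to a question raised by Semmes in 1991. The parameterization can be made to fail on every open subset of a surface ball, or at a single point of an otherwise smooth surface. The bilateral beta numbers can be made to decay at any regular rate that is not square summable. The square summability condition of Toro and of David and Toro, which underlies Krandel's extension of Jones's Lipschitz decomposition theorem, is therefore sharp even among chord-arc surfaces. The proof combines an idea of Bishop about carpets with sparse holes, a sequence of normal corrugations, and the traveling salesman theorem.
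\end{abstract}

\textbf{Mathematics Subject Classification:} 28A75, 30L05, 49Q15

\tableofcontents

\section{Introduction}

\subsection{Overview}
A rough domain is much easier to study once it has been parameterized. Jones \cite{Jon90} used the Riemann map to cut a simply connected planar domain with rectifiable boundary into Lipschitz pieces of controlled total length. There is no Riemann map in $\R^{d+1}$ when $d\geq2$, and Krandel's extension of Jones's theorem \cite{Kra22} relies instead on parameterizations of Reifenberg type. These exist when the boundary is close to a plane at every scale.

\begin{definition}[bilateral beta number]
Let $M\subseteq\R^{d+1}$ be closed, $x\in M$ and $r>0$. We set
\[
b\beta_M(x,r)=\inf_P\frac1r\max\Big\{\sup_{y\in M\cap B(x,r)}\dist(y,P),\ \sup_{y\in P\cap B(x,r)}\dist(y,M)\Big\},
\]
where $P$ runs over the $d$-planes through $x$. The set $M$ is \emph{Reifenberg flat} if these numbers are uniformly small.
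\end{definition}

Reifenberg flat sets have local bi-H\"older parameterizations \cite{Rei60}. A bound on the sum of the squares gives more.

\begin{theorem}[cf. \cite{Tor95}, \cite{DT12}]\label{t:DT}
There is $\epsilon_0(d)>0$ with the following property. Suppose that $M\subseteq\R^{d+1}$ is closed, that $b\beta_M(x,r)\leq\epsilon_0$ for all $x\in M$ and all $r$ below some $r_0>0$, and that
\begin{equation}\label{e:dini}
\sup_{x\in M}\ \sum_{l\geq0}b\beta_M(x,2^{-l})^2<\infty .
\end{equation}
Then each point has a neighborhood in $M$ that is bi-Lipschitz equivalent to an open subset of $\R^d$.
\end{theorem}

An averaged form of \eqref{e:dini} is the second hypothesis of \cite[Theorem A]{Kra22}. Its role is to make the parameterization bi-Lipschitz, and without it that paper obtains covers with bounded overlap in place of decompositions. Flatness alone cannot give a bi-Lipschitz parameterization, because a Reifenberg flat set may be a snowflake. For curves, however, all that is missing is a bound on length: arclength is a bi-Lipschitz parameter on a chord-arc curve, whether or not \eqref{e:dini} holds. Semmes \cite{Sem91a} introduced the corresponding class of hypersurfaces.

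\begin{definition}[chord-arc surfaces]\label{d:cassc}
Let $\Omega\subseteq\R^{d+1}$ be a domain of locally finite perimeter whose inner unit normal $\nu$ is defined $\sH^d$-almost everywhere on $M=\partial\Omega$. Let $\gamma_M(r)$ be the infimum of the numbers $\gamma>0$ such that, for each ball $B=B(x,r)$ with $x\in M$, there is a unit vector $e$ satisfying
\begin{enumerate}[label=(\roman*)]
\item a point $y\in B$ lies in $\Omega$ if $(y-x)\cdot e>\gamma r$, and outside $\overline\Omega$ if $(y-x)\cdot e<-\gamma r$,
\item $(1-\gamma)\omega_dr^d\leq\sH^d(M\cap B)\leq(1+\gamma)\omega_dr^d$,
\item $\int_{M\cap B}|\nu-e|\,d\sH^d\leq\gamma\,\sH^d(M\cap B)$.
\end{enumerate}
We call $M$ an \emph{$\epsilon$-chord-arc surface} if $\gamma_M(r)\leq\epsilon$ for all $r>0$. We call it \emph{vanishing} if in addition $\gamma_M(r)\to0$ as $r\to0$.
\end{definition}

Thus $M$ is Reifenberg flat, has almost exactly the area of a plane in every ball, and has a normal with small BMO norm. These conditions include the ones used by Semmes and by Kenig and Toro \cite{KT97}. They are partly redundant, but we will check all three.

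\begin{question}[Semmes \cite{Sem91b}]\label{q:semmes}
Let $d\geq2$. If $\epsilon$ is small enough, does every $\epsilon$-chord-arc surface in $\R^{d+1}$ have a bi-Lipschitz parameterization by $\R^d$?
\end{question}

Semmes \cite{Sem91b} constructed parameterizations that are bi-H\"older with exponent close to $1$ and belong to $W^{1,p}_{\mathrm{loc}}$ for large $p$. When $d=2$ he also obtained quasisymmetric ones. Bi-Lipschitz parameterizations are known under additional hypotheses. Besides Theorem \ref{t:DT}, these include square integrable curvature when $d=2$ \cite{Tor94}, \cite{MS95}, \cite{BZ22}, and a square summability condition on the oscillation of the normal \cite{Mer17}. In the other direction, there are Ahlfors regular spaces with good connectivity properties and no bi-Lipschitz parameterization. They were found by Semmes \cite{Sem96} in dimension three, by Laakso \cite{Laa02} among abstract surfaces, and by Bishop \cite{Bis07} among surfaces in $\R^3$. To our knowledge, none of these was shown to have small chord-arc constant, and Question \ref{q:semmes} has remained open for every $d\geq2$. We prove that the answer is no.

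\begin{maintheorem}\label{t:A}
Let $d\geq2$ and $\epsilon>0$. Let $(\theta_l)_{l\geq0}$ be a nonincreasing sequence of positive numbers such that
\begin{equation}\label{e:theta}
\theta_l\to0,\qquad \frac{\theta_{l+1}}{\theta_l}\to1,\qquad \sum_l\theta_l^2=\infty .
\end{equation}
There is a homeomorphism $f$ of $\R^{d+1}$, equal to the identity outside $B(0,2)$, such that $M=f(\R^d\times\{0\})$ has the following properties:
\begin{enumerate}[label=(\roman*)]
\item $M$ is a vanishing $\epsilon$-chord-arc surface,
\item $b\beta_M(x,2^{-l})\leq\theta_l$ for all $x\in M$ and $l\geq0$,
\item $M\cap B(0,1)$ is nonempty and contains no bi-Lipschitz image of a ball of $\R^d$.
\end{enumerate}
\end{maintheorem}

By invariance of domain, no nonempty open subset of $M\cap B(0,1)$ has a bi-Lipschitz embedding into $\R^d$. One admissible choice is $\theta_l=((l+2)\log(l+2))^{-1/2}$.

Theorems \ref{t:DT} and \ref{t:A} together give an exact threshold. Let $(\theta_l)$ be nonincreasing and satisfy the first two conditions in \eqref{e:theta}. Then the vanishing chord-arc surfaces that obey (ii) are all locally bi-Lipschitz to $\R^d$ if and only if $\sum\theta_l^2<\infty$. In particular, the square sum hypothesis in \cite[Theorem A]{Kra22} cannot be removed by finding a better bi-Lipschitz parameterization, even when the boundary has asymptotically Euclidean area.

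The failure is not a matter of having many singular points. It also occurs, in quantitative form, in Semmes's original setting of a priori smooth surfaces.

\begin{maintheorem}\label{t:B}
Let $d\geq2$ and $\epsilon>0$.
\begin{enumerate}[label=(\roman*)]
\item There is a vanishing $\epsilon$-chord-arc surface $M\ni0$ in $\R^{d+1}$ that is $C^\infty$ away from $0$ and satisfies $\sum_lb\beta_M(x,2^{-l})^2<\infty$ at every $x\in M$, but in which no neighborhood of $0$ is bi-Lipschitz equivalent to an open subset of $\R^d$.
\item For every $L\geq1$ there is a $C^\infty$ $\epsilon$-chord-arc surface in $\R^{d+1}$ that agrees with a plane outside a ball and has no $L$-bi-Lipschitz parameterization by $\R^d$.
\end{enumerate}
\end{maintheorem}

The obstruction we use comes from Bishop \cite{Bis07}, who constructed an $A_1$ weight on the plane that is not comparable to any quasiconformal Jacobian. His idea is that a carpet can have holes so sparse that its copies in the plane must contain rectifiable curves, and yet numerous enough to let the metric blow up on the carpet. Section \ref{s:curves} is a quantitative $d$-dimensional form of the first half of this idea. What we add is a way to produce the blow-up on a hypersurface with vanishing flatness and vanishing area excess, in every dimension and at every rate allowed by \eqref{e:theta}. Our corrugations are of the kind introduced by Nash \cite{Nas54}; see \cite{DT99} for related constructions of flat snowflakes. We bound lengths from below as Bishop and Jones do for wiggly sets \cite{BJ97}.

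\subsection{Outline of the paper and of the proofs}
Section \ref{s:prelim} sets up notation and describes a single corrugation. Section \ref{s:curves} shows how to steer a path in $\R^d$ around sparse families of balls. We build the surface in Section \ref{s:construction}, estimate its chord-arc constant in Section \ref{s:chordarc}, and prove Theorems \ref{t:A} and \ref{t:B} in Section \ref{s:proofs}.

The surface is a limit of smooth surfaces $M_k$. We pass from $M_k$ to $M_{k+1}$ by a normal corrugation of wavelength $r_k$ and slope $\delta_k$, whose profile is not affine along any line. A curve that stays in the corrugated region is bent by about $\delta_k$ at scale $r_k$, so its length is at least a multiple of $\sum\delta_k^2$. Area grows at a comparable rate. To control the area, we periodically freeze a family of balls of some radius $s$ and spacing $Ns$, which we call \emph{holes}. The holes occupy a proportion of about $N^{-d}$ of the surface. If the sum of $\delta_k^2$ between consecutive freezings is $\eta N^{-d}$, then the total relative gain in area is $O(\eta)$, however long the process runs.

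In $\R^d$, on the other hand, a path can avoid one such family of balls at the cost of multiplying its length by $1+O(N^{-d-1})$. After $N^{d+1}$ freezings, a bi-Lipschitz chart would therefore give a curve of bounded length that avoids every hole. On the surface, any such curve has length at least a multiple of $\eta N$. We repeat the whole process with $\eta\to0$ and $\eta N\to\infty$.

\section{Preliminaries}\label{s:prelim}

\subsection{Conventions and basic definitions}
Throughout, $d\geq2$. The letters $C$ and $c$ denote positive constants that depend only on $d$. Those with subscripts keep their values, and the others may change from line to line. The same dependence is understood in the notation $O(\cdot)$. We identify $\R^d$ with $\R^d\times\{0\}$ and write $\bH=\R^d\times(0,\infty)$. Hausdorff measure $\sH^d$ is normalized to agree with Lebesgue measure on $\R^d$, and $\omega_d$ is the measure of the unit ball there. Balls are open. A set is \emph{$s$-separated} if its distinct points are at distance at least $s$. A map $F$ is \emph{$L$-bi-Lipschitz} if $L^{-1}|x-y|\leq|F(x)-F(y)|\leq L|x-y|$.

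We will use one half of the traveling salesman theorem. For a dyadic cube $Q$ of side $\ell(Q)$ and a set $\Gamma$, let $\beta_\Gamma(3Q)$ be the infimum over lines $\lambda$ of $\ell(Q)^{-1}\sup_{y\in\Gamma\cap3Q}\dist(y,\lambda)$.

\begin{theorem}[\cite{Jon90}, \cite{Oki92}]\label{t:tst}
If $\Gamma\subseteq\R^{d+1}$ is compact and connected, then
\[
\sum_Q\beta_\Gamma(3Q)^2\ell(Q)\leq C\,\sH^1(\Gamma),
\]
where the sum is over the dyadic cubes that meet $\Gamma$.
\end{theorem}

\subsection{Smooth surfaces with bounded curvature}
By a \emph{smooth surface} we mean the boundary $M$ of a domain $\Omega$ that is the image of $\bH$ under a $C^\infty$ diffeomorphism of $\R^{d+1}$ equal to the identity outside a bounded set. Let $\nu$ be its inner unit normal. We say that $M$ has \emph{curvature at most $\kappa$} if
\begin{equation}\label{e:curv}
|\nu(x)-\nu(y)|\leq\kappa|x-y|,\qquad|\nu(x)\cdot(y-x)|\leq\kappa|x-y|^2\qquad\text{for all }x,y\in M .
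\end{equation}

\begin{lemma}\label{l:graph}
There is $c_1>0$ such that the following hold whenever $M$ has curvature at most $\kappa$, $x\in M$ and $\kappa r\leq c_1$.
\begin{enumerate}[label=(\roman*)]
\item A point $y\in B(x,r)$ lies in $\Omega$ if $(y-x)\cdot\nu(x)>\kappa r^2$, and outside $\overline\Omega$ if $(y-x)\cdot\nu(x)<-\kappa r^2$.
\item $|\sH^d(M\cap B(x,r))-\omega_dr^d|\leq C\kappa r^{d+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be the tangent plane at $x$. By \eqref{e:curv}, the set $M\cap B(x,2r)$ lies within $4\kappa r^2$ of $P$, and its chords and tangent planes make angles at most $C\kappa r$ with $P$. Consider the part of $M$ in the cylinder of radius $r$ and height $2r$ centered at $x$ with axis $\nu(x)$. Orthogonal projection onto $P$ is an injective local diffeomorphism on this part. Its image is open and relatively closed in the disk $P\cap B(x,r)$. So this part of $M$ is the graph of a $C\kappa r$-Lipschitz function on the whole disk, with $\Omega$ lying above it. Both claims follow from this and \eqref{e:curv}.
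\end{proof}

\subsection{Corrugations}
All of our corrugations use the profile
\[
\phi(x)=\sum_{j=1}^{d+1}3^{-j}\cos x_j,\qquad x\in\R^{d+1}.
\]
Note that $|\phi|\leq1$ and $|\nabla\phi|\leq1$.

\begin{lemma}\label{l:profile}
There is $c_0\in(0,1)$ such that $\max_I|\phi-A|\geq c_0$ for every segment $I$ of length $1/2$ and every affine function $A$.
\end{lemma}
\begin{proof}
The distance in $C[0,1/2]$ from $t\mapsto\phi(x+tv)$ to the affine functions is continuous in $(x,v)\in\R^{d+1}\times\mathbb S^d$ and periodic in $x$. It is therefore enough to show that it never vanishes. If it did, then $t\mapsto\phi(x+tv)$, being analytic and bounded, would be constant on $\R$. Put $\xi=\max_j|v_j|>0$. The coefficient of $e^{i\xi t}$ in this trigonometric sum is $\frac12\sum_{|v_j|=\xi}3^{-j}e^{\pm ix_j}$. This is not zero, since its first term is larger in modulus than all the others together.
\end{proof}

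Let $H\subseteq\R^{d+1}$ have bounded complement and let $r>0$. The \emph{cutoff for $H$ at scale $r$} is the function $\chi$ obtained by mollifying the indicator of $\{\dist(\cdot,H)>r/2\}$ at scale $r/4$. It vanishes near $H$, equals $1$ where $\dist(\cdot,H)\geq r$, and satisfies $0\leq\chi\leq1$ and $|D^j\chi|\leq Cr^{-j}$ for $j=1,2$.

\begin{lemma}[one corrugation]\label{l:corrugation}
There are $c_2>0$ and $C_1\geq1$ with the following property. Let $M$ be a smooth surface with curvature at most $\kappa$, let $\kappa r\leq\delta\leq c_2$, and let $\chi$ be the cutoff for a set $H$ at scale $r$. There is a smooth vector field $V$ on $\R^{d+1}$, with $|V|\leq1$ everywhere and $|V-\nu|\leq\kappa r$ on $M$, such that
\begin{equation}\label{e:sigma}
\sigma(x)=x+\delta r\,\chi(x)\,\phi(x/r)\,V(x)
\end{equation}
is a diffeomorphism of $\R^{d+1}$ and
\begin{enumerate}[label=(\roman*)]
\item $|\sigma(x)-x|\leq\delta r$ and $\|D\sigma(x)-\mathrm{Id}\|\leq1/2$ for all $x$,
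\item $\sigma(M)$ has curvature at most $C_1\delta/r$,
\item the Jacobian of $\sigma|_M$ is at most $1+C\delta^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Kirszbraun's theorem, $\nu$ extends to a $\kappa$-Lipschitz map from $\R^{d+1}$ to the closed unit ball. Let $V$ be the mollification of this extension at scale $r$. Then $|V-\nu|\leq\kappa r$ on $M$, $\|DV\|\leq\kappa$ and $|D^2V|\leq C\kappa/r$. The function $h=\delta r\chi\phi(\cdot/r)$ satisfies $|D^jh|\leq C\delta r^{1-j}$ for $j=0,1,2$, and the same bounds hold for $hV$ because $\kappa r\leq1$. If $c_2$ is small, this gives (i) and shows that $\sigma$ is a diffeomorphism.

Let $x,y\in M$ and $A=D\sigma(x)$. The inner normal of $\sigma(M)$ at $\sigma(x)$ is $A^{-T}\nu(x)/|A^{-T}\nu(x)|$, which is a $C$-Lipschitz function of $(A,\nu(x))$. Both $D\sigma$ and $\nu$ are $C\delta/r$-Lipschitz, and $|x-y|\leq2|\sigma(x)-\sigma(y)|$. This proves the first inequality in \eqref{e:curv} for $\sigma(M)$. For the second, Taylor's formula gives
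\[
|A^{-T}\nu(x)\cdot(\sigma(y)-\sigma(x))|\leq|\nu(x)\cdot(y-x)|+C\frac\delta r|y-x|^2\leq C\frac\delta r|y-x|^2,
\]
and $|A^{-T}\nu(x)|\geq2/3$. This proves (ii).

Finally, let $w$ be a unit tangent vector to $M$. Then $D\sigma\,w=w+(\partial_wh)V+h\,\partial_wV$, where $|\partial_wh|\leq C\delta$, $|w\cdot V|\leq\delta$ and $|h\,\partial_wV|\leq\delta^2$. Hence $|D\sigma\,w|^2\leq1+C\delta^2$, which implies (iii).
\end{proof}

\section{Paths that avoid sparse balls}\label{s:curves}
This section takes place in $\R^d$, and it is the only place where we need $d\geq2$. The important point is that the exponent in \eqref{e:length} is $d+1$, while the balls at each level occupy a proportion of order $K^{-d}$ of the space.

\begin{proposition}\label{p:avoid}
There is $K_0=K_0(d)$ with the following property. Let $K\geq K_0$, let $I\subseteq\R^d$ be a segment of length $a_0$, and let $a_1,\dots,a_q>0$ satisfy $a_i\leq K^{-d-2}a_{i-1}$. For $1\leq i\leq q$, let $P_i\subseteq\R^d$ be $Ka_i$-separated. Then there is a polygonal path $\alpha$ within distance $a_0/4$ of $I$ such that $\diam\alpha\geq a_0/2$, $\dist(\alpha,P_i)>a_i$ for every $i$, and
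\begin{equation}\label{e:length}
\operatorname{length}(\alpha)\leq a_0\exp\big(CqK^{-d-1}\big).
\end{equation}
\end{proposition}
\begin{proof}
Put $\ell_i=(1+C_*K^{-d-1})^ia_0$, where $C_*$ is a large constant depending only on $d$. Starting from $\alpha_0=I$, we construct polygonal paths $\alpha_i$ such that
\begin{enumerate}[label=(\alph*)]
\item $\alpha_i$ has length at most $\ell_i$ and at most $2\ell_i/a_i$ vertices, endpoints included,
\item $\dist(\alpha_i,P_i)\geq2a_i$,
\item each point of $\alpha_i$ is within $2Ka_i$ of $\alpha_{i-1}$, and each endpoint of $\alpha_i$ is within $2Ka_i$ of the corresponding endpoint of $\alpha_{i-1}$.
\end{enumerate}
For $K$ large we have $\sum_{j>i}2Ka_j\leq4K^{-d-1}a_i\leq a_i/4$ for all $i\geq0$. It follows that the endpoints of every $\alpha_i$ are at least $a_0/2$ apart, and that $\alpha=\alpha_q$ has the required properties.

Suppose that $\alpha_{i-1}$ has been constructed, and write $a=a_i$, $P=P_i$ and $\ell=\ell_{i-1}$. The number $v$ of vertices of $\alpha_{i-1}$ satisfies
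\begin{equation}\label{e:vertices}
v\leq2K^{-d-2}\ell/a .
\end{equation}

We first translate the path. Choose $w$ uniformly at random in $B(0,Ka)$, and let $h$ be the number of pairs $(S,p)$ such that $S$ is an edge of $\alpha_{i-1}$, $p\in P$, and $\dist(p,S+w)<2a$. For a given edge $S$, only the points $p$ within $2Ka$ of $S$ can contribute, and there are at most $C(1+|S|/(Ka))$ of these. For each of them the relevant vectors $w$ lie within $2a$ of a line, so they have probability at most $CK^{1-d}$. We can therefore fix $w$ so that
\begin{equation}\label{e:hits}
h\leq CK^{1-d}\Big(v+\frac\ell{Ka}\Big)\leq CK^{-d}\,\frac\ell a .
\end{equation}

Let $R=Ka/3$. The closed balls $\overline B(p,R)$, $p\in P$, are disjoint. We modify each maximal subpath of $\alpha_{i-1}+w$ that lies in some $B(p,R)$ and meets $B(p,2a)$. There are two cases.

At most $h$ of these subpaths contain no vertex. Each of them is a chord of its ball. In suitable coordinates on a $2$-plane, with origin $p$, it runs from $(-b,y)$ to $(b,y)$, where $0\leq y<2a$ and $b\geq R/2$. Replace it with the two segments joining its ends to $(0,4a)$. These avoid $B(p,2a)$: their second coordinate is at least $2a$ when the first is at most $b/2$ in absolute value, and $b/2\geq2a$. The added length is at most $16a^2/b\leq Ca/K$.

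At most $v$ of the subpaths contain a vertex. If such a subpath contains an endpoint of the path, we delete it; it cannot contain both endpoints, since $2R<a_0/2$. Otherwise its ends lie on $\partial B(p,R)$. We then replace it with the two segments joining its ends to the midpoint of a shortest arc between them on this sphere. These segments stay at distance at least $R/\sqrt2\geq2a$ from $p$ and have total length at most $2Ka$.

The resulting path $\alpha_i$ satisfies (b) and (c). By \eqref{e:vertices} and \eqref{e:hits}, its length is at most
\[
\ell+Cha/K+2Kav\leq(1+CK^{-d-1})\ell,
\]
and it has at most $4v+3h\leq CK^{-d}\ell/a$ vertices. This gives (a) if $C_*$ and $K_0$ are large enough.
\end{proof}

\section{The construction of the surface}\label{s:construction}
The construction depends on the following data:
\begin{itemize}
\item a number $\eta>0$, always assumed to be small in terms of $d$,
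\item a nonincreasing positive sequence $(\theta_l)$ satisfying \eqref{e:theta},
\item a set $\sS$ of positive integers and, for each $m\in\sS$, a ball $B_m=B(x_m,t_m)$ with $x_m\in\R^d$ and $2B_m\subseteq B(0,2)$.
\end{itemize}

\subsection{Generations, blocks and stages}
Fix an integer $u\geq2$ so that $\rho=2^{-u}$ satisfies
\begin{equation}\label{e:rho}
2C_1\rho\leq1,\qquad C_2\rho\leq c_0/4,
\end{equation}
where $C_2$ is the constant in \eqref{e:height} below. This is not circular, because none of our constants $C$ depends on $\rho$ or $\eta$. Put
\[
r_k=\rho^k,\qquad\delta_k=\theta_{uk},\qquad\kappa_k=2C_1\rho\,\frac{\delta_k}{r_k}.
\]
Then $\delta_k$ decreases to $0$, $\sum\delta_k^2=\infty$ and $\kappa_kr_k\leq\delta_k$. Choose $k_*\geq0$ so that $\delta_k\leq\eta$ and $\delta_k\leq2\delta_{k+1}$ for all $k\geq k_*$. We call the integers $k\geq k_*$ \emph{generations}.

To each $m\in\sS$ we assign the numbers
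\begin{equation}\label{e:parameters}
\eta_m=2^{-m}\eta,\qquad N=4^{m+3},\qquad\tau=\eta_mN^{-d},\qquad q=N^{d+1},
\end{equation}
and generations $k_1<k_2<\dots<k_{q+1}$. We suppress the dependence on $m$ when it is clear. The interval $[k_1,k_{q+1})$ is called \emph{stage $m$}, and $[k_i,k_{i+1})$ is its $i$-th \emph{block}. Writing $s_i=r_{k_i}$, we require that each stage begin after the earlier stages end, and that
\begin{gather}
\tau\leq\sum_{k_i\leq k<k_{i+1}}\delta_k^2\leq2\tau\qquad\text{for }1\leq i\leq q,\label{e:block}\\
s_1\leq N^{-d-3}t_m,\qquad s_{i+1}\leq N^{-d-2}s_i,\qquad N\delta_{k_1}\leq c_1 .\label{e:gaps}
\end{gather}
To arrange this, take $k_1$ very large and end each block as soon as its sum reaches $\tau$. Since $\delta_k\to0$, the blocks can be made as long as we wish.

\subsection{Holes and corrugations}
We define smooth surfaces $M_k=\partial\Omega_k$ with curvature at most $\kappa_k$, beginning with $\Omega_{k_*}=\bH$. Their inner normals are denoted by $\nu_k$.

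When we reach the first generation $k_i$ of a block of stage $m$, we choose a maximal $Ns_i$-separated set $Z_i\subseteq M_{k_i}$. The balls $B(z,s_i)$, $z\in Z_i$, are the \emph{holes} of this block. The \emph{frozen set} of the block is
\[
H_i=(\R^{d+1}\setminus2B_m)\cup\bigcup_{i'\leq i}\ \bigcup_{z\in Z_{i'}}B(z,s_{i'}).
\]
Only holes from the current stage appear in $H_i$. For each generation $k$ in this block, let $\chi_k$ be the cutoff for $H_i$ at scale $r_k$. If $k$ belongs to no stage, let $\chi_k=0$, which is the cutoff for $\R^{d+1}$.

Apply Lemma \ref{l:corrugation} to $M_k$ with $(\kappa,r,\delta,\chi)=(\kappa_k,r_k,\delta_k,\chi_k)$. This gives a vector field $V_k$ and a diffeomorphism $\sigma_k$, and we set $\Omega_{k+1}=\sigma_k(\Omega_k)$. The curvature of $M_{k+1}$ is at most
\[
C_1\frac{\delta_k}{r_k}=C_1\rho\,\frac{\delta_k}{r_{k+1}}\leq\kappa_{k+1},
\]
so the induction continues. Observe that every $\sigma_k$ with $k_i\leq k<k_{q+1}$ fixes $H_i$ pointwise. Since these maps are bijections, they also preserve the complement of $H_i$.

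\subsection{Passing to the limit}
For $k\leq j$ let $f_{k,j}=\sigma_{j-1}\circ\dots\circ\sigma_k$. Lemma \ref{l:corrugation}(i) gives $|f_{k,j+1}-f_{k,j}|\leq\delta_jr_j$. It also shows that each $\sigma_l^{-1}$ is $2$-Lipschitz, so $|f_{k,j+1}^{-1}-f_{k,j}^{-1}|\leq2^{j-k}r_j$. As $\rho\leq1/4$, both the maps $f_{k,j}$ and their inverses converge uniformly when $j\to\infty$. The limit $f_{k,\infty}$ is therefore a homeomorphism of $\R^{d+1}$, and
\begin{equation}\label{e:move}
|f_{k,j}(x)-x|\leq2\delta_kr_k\qquad\text{for all }x\in\R^{d+1}\text{ and }k\leq j\leq\infty .
\end{equation}
We define
\[
f=f_{k_*,\infty},\qquad\Omega=f(\bH),\qquad M=\partial\Omega=f(\R^d).
\]
Then $f$ is the identity outside $B(0,2)$, and $\Omega=f_{k,\infty}(\Omega_k)$ for every $k$.

\section{Bounds for the chord-arc constant}\label{s:chordarc}
For $r>0$, let $k(r)$ be the first generation $k$ with $r_k\leq r$. Either $r<r_k/\rho$, or else $k=k_*$ and $M_k$ is a plane. In both cases,
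\begin{equation}\label{e:curvr}
M_{k(r)}\text{ has curvature at most }2C_1\delta_{k(r)}/r .
\end{equation}
Let $\eta(k)$ be the sum of $\eta_m$ over the stages that contain a generation greater than or equal to $k$. Then $\eta(k)\leq\eta$, and $\eta(k)\to0$ as $k\to\infty$. The goal of this section is the following estimate.

\begin{proposition}\label{p:chordarc}
The domain $\Omega$ has locally finite perimeter, and its normal is defined $\sH^d$-almost everywhere on $M$. For $x\in M$, $r>0$ and $k=k(r)$, we have
\[
b\beta_M(x,r)\leq C\delta_k,\qquad\gamma_M(r)\leq C\big(\delta_k+\eta(k)\big)^{1/2}.
\]
\end{proposition}

\subsection{Flatness}

\begin{lemma}\label{l:flat}
Let $x\in M$, $r>0$ and $k=k(r)$. There is a unit vector $e$ such that a point $y\in B(x,2r)$ lies in $\Omega$ if $(y-x)\cdot e>C\delta_kr$, and outside $\overline\Omega$ if $(y-x)\cdot e<-C\delta_kr$. In particular, $b\beta_M(x,r)\leq C\delta_k$.
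\end{lemma}
\begin{proof}
Let $x'=f_{k,\infty}^{-1}(x)\in M_k$, $y'=f_{k,\infty}^{-1}(y)$ and $e=\nu_k(x')$. By \eqref{e:move}, $y'\in B(x',3r)$, and $(y'-x')\cdot e$ differs from $(y-x)\cdot e$ by at most $4\delta_kr$. The first claim now follows from \eqref{e:curvr} and Lemma \ref{l:graph}(i), applied to $M_k$ in $B(x',3r)$.

It follows that $M\cap B(x,r)$ lies within $C\delta_kr$ of $P=x+e^\perp$. Conversely, the segment of length $4C\delta_kr$ in direction $e$ centered at any point of $P\cap B(x,r)$ joins $\Omega$ to its exterior, and so meets $M$.
\end{proof}

\subsection{Surface area}
Let $\mu_j$ be the restriction of $\sH^d$ to $M_j$, and put
\[
\Theta_j=\sup\big\{r^{-d}\mu_l(B(x,r)):k_*\leq l\leq j,\ x\in\R^{d+1},\ r>0\big\}.
\]
This is finite, since each $M_l$ is a bi-Lipschitz image of $\R^d$. The next lemma charges the area created in a block to the holes of that block.

\begin{lemma}\label{l:area}
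If $k_*\leq k\leq j<\infty$, $r\geq r_k$ and $x\in\R^{d+1}$, then
\[
\mu_j(B(x,r))\leq\mu_k\big(B(x,(1+2\delta_k)r)\big)+C\eta(k)\Theta_jr^d .
\]
\end{lemma}
\begin{proof}
For $k\leq l\leq j$, let $X_l=f_{l,j}^{-1}(M_j\cap B(x,r))\subseteq M_l$. By \eqref{e:move}, we have $X_l\subseteq B(x,(1+2\delta_k)r)\subseteq B(x,2r)$. If $l$ belongs to no stage, then $X_{l+1}=X_l$. If $l$ belongs to the $i$-th block of a stage, then $\sigma_l$ is the identity near $H_i$, so Lemma \ref{l:corrugation}(iii) gives
\[
\sH^d(X_{l+1})\leq\sH^d(X_l)+C\delta_l^2\,\sH^d(X_l\setminus H_i).
\]
It therefore suffices to fix a stage $m$ that meets $[k,j)$ and to prove that
\begin{equation}\label{e:carleson}
\sum_i\ \sum_{l\in[k_i,k_{i+1})\cap[k,j)}\delta_l^2\,\sH^d(X_l\setminus H_i)\leq C\eta_m\Theta_jr^d .
\end{equation}

By \eqref{e:block}, the first two blocks of the stage that meet $[k,j)$ contribute at most $4\tau\Theta_j(2r)^d$, and $\tau\leq\eta_m$. Let $J$ be the set of indices of the remaining blocks that meet $[k,j)$. For $i\in J$ we have $k_{i-1}\geq k$, so $Ns_i\leq s_{i-1}\leq r$. Define
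\[
Z_i'=\{z\in Z_i:B(z,Ns_i)\text{ meets }X_{k_i}\setminus H_i\}.
\]
Since $Z_i$ is maximal, the balls $B(z,Ns_i)$ with $z\in Z_i'$ cover $X_{k_i}\setminus H_i$. By \eqref{e:gaps}, $\kappa_{k_i}Ns_i\leq c_1$. Lemma \ref{l:graph}(ii), applied at the radii $Ns_i$ and $s_i/2$, then shows that
\[
\mu_{k_i}(B(z,Ns_i))\leq CN^d\mu_{k_i}(B(z,s_i/2))\qquad\text{for }z\in Z_i .
\]
If $l<j$ lies in the $i$-th block, then $f_{k_i,l}$ maps $X_{k_i}\setminus H_i$ onto $X_l\setminus H_i$, with Jacobian at most $e^{C\tau}\leq2$. Hence
\begin{equation}\label{e:charge}
\sH^d(X_l\setminus H_i)\leq CN^d\sum_{z\in Z_i'}\mu_{k_i}(B(z,s_i/2)).
\end{equation}

The balls $B(z,s_i/2)$, for $i\in J$ and $z\in Z_i'$, lie in $B(x,4r)$. We claim that they are disjoint. This is clear for a fixed $i$. If $i'<i$, $z'\in Z_{i'}'$ and $z\in Z_i'$, then $z$ is within $Ns_i$ of a point outside $H_i\supseteq B(z',s_{i'})$. By \eqref{e:gaps},
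\[
|z-z'|\geq s_{i'}-Ns_i\geq(s_{i'}+s_i)/2,
\]
which proves the claim.

Let $j'=\min\{j,k_{q+1}\}$. Holes stay frozen until the end of their stage, so $\mu_{k_i}$ and $\mu_{j'}$ agree on $B(z,s_i)$ for $z\in Z_i$. By \eqref{e:block} and \eqref{e:charge}, the blocks in $J$ therefore contribute at most
\[
C\tau N^d\mu_{j'}(B(x,4r))\leq C\eta_m\Theta_jr^d .
\]
This proves \eqref{e:carleson}.
\end{proof}

\begin{lemma}\label{l:upper}
If $x\in M$, $r>0$ and $j\geq k=k(r)$, then
\[
\mu_j(B(x,r))\leq\big(1+C\delta_k+C\eta(k)\big)\omega_dr^d .
\]
\end{lemma}
\begin{proof}
We first bound $\Theta_j$. Consider any $l\leq j$ and any ball $B(y,s)$. If $k(s)>l$, then $s<r_l$, and Lemma \ref{l:graph}(ii) gives $\mu_l(B(y,s))\leq Cs^d$. If $k(s)\leq l$, then \eqref{e:curvr} and Lemma \ref{l:graph}(ii) give $\mu_{k(s)}(B(y,2s))\leq Cs^d$, so Lemma \ref{l:area} yields $\mu_l(B(y,s))\leq(C+C\eta\Theta_j)s^d$. Thus $\Theta_j\leq C+C\eta\Theta_j$. Since $\Theta_j$ is finite and $\eta$ is small, $\Theta_j\leq C$.

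Now let $x'=f_{k,\infty}^{-1}(x)\in M_k$. By \eqref{e:move}, $B(x,(1+2\delta_k)r)\subseteq B(x',(1+4\delta_k)r)$. By \eqref{e:curvr} and Lemma \ref{l:graph}(ii), the latter ball has $\mu_k$-measure at most $(1+C\delta_k)\omega_dr^d$. One more application of Lemma \ref{l:area} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:chordarc}]
The bound on $b\beta_M$ and condition (i) of Definition \ref{d:cassc} come from Lemma \ref{l:flat}. Because $\delta_k\to0$, that lemma also shows that $\Omega$ has Lebesgue density $1/2$ at every point of $M$. In particular $M$ is a Lebesgue null set. The indicators of $\Omega_j$ converge to the indicator of $\Omega$ at each point outside $M$, and hence in $L^1_{\mathrm{loc}}$. By Lemma \ref{l:upper} and the lower semicontinuity of perimeter, $\Omega$ has locally finite perimeter.

By the theorems of De Giorgi and Federer \cite[Chapters 15 and 16]{Mag12}, the perimeter measure of $\Omega$ is $\sH^d$ restricted to the set of points of density $1/2$, and the normal exists almost everywhere on that set. Here that set is $M$. Lemma \ref{l:upper} and lower semicontinuity therefore give, for $B=B(x,r)$,
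\begin{equation}\label{e:upperM}
\sH^d(M\cap B)\leq\big(1+C\delta_k+C\eta(k)\big)\omega_dr^d .
\end{equation}

For almost every $s<r$, the Gauss--Green formula on $\Omega\cap B(x,s)$ gives
\[
\int_{M\cap B(x,s)}\nu\,d\sH^d=\int_{\Omega\cap\partial B(x,s)}\frac{y-x}{s}\,d\sH^d(y).
\]
Let $e$ be as in Lemma \ref{l:flat} and let $s>r/2$. The set $\Omega\cap\partial B(x,s)$ differs from the hemisphere in direction $e$ by a set of measure at most $C\delta_kr^d$, and the integral over that hemisphere is $\omega_ds^de$. Letting $s$ increase to $r$, we obtain
\begin{equation}\label{e:flux}
\int_{M\cap B}\nu\cdot e\,d\sH^d\geq(1-C\delta_k)\omega_dr^d .
\end{equation}
This bounds $\sH^d(M\cap B)$ from below, and with \eqref{e:upperM} it gives condition (ii) of Definition \ref{d:cassc}. Finally, \eqref{e:upperM} and \eqref{e:flux} imply
\[
\int_{M\cap B}|\nu-e|^2\,d\sH^d=2\int_{M\cap B}(1-\nu\cdot e)\,d\sH^d\leq C\big(\delta_k+\eta(k)\big)r^d .
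\]
Condition (iii) follows by the Cauchy--Schwarz inequality.
\end{proof}

\section{The proofs of Theorems \ref{t:A} and \ref{t:B}}\label{s:proofs}

\subsection{Curves that avoid the holes are long}
Fix a stage $m\in\sS$. Its \emph{carpet} is the set
\[
E_m=\{x\in M\cap B_m:|x-z|\geq5s_i\text{ for all }1\leq i\leq q\text{ and }z\in Z_i\}.
\]

\begin{lemma}\label{l:long}
If $\Gamma\subseteq E_m$ is the image of a continuous path and $\diam\Gamma>2s_1$, then
\[
\sH^1(\Gamma)\geq c\,\eta_mN\diam\Gamma .
\]
\end{lemma}
\begin{proof}
Let $k$ be a generation in stage $m$, write $r=r_k$ and $\delta=\delta_k$, and fix $x\in\Gamma$. The distance from $x$ to the frozen set of the block containing $k$ is at least $4r$. Hence $\chi_k=1$ on $B(x,3r)$. Put $x'=f_{k,\infty}^{-1}(x)\in M_k$ and $e=\nu_k(x')$, and define
\[
\psi(y)=\frac{(y-x')\cdot e}{\delta r}-\phi(y/r),\qquad y\in\R^{d+1}.
\]
We claim that
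\begin{equation}\label{e:height}
|\psi(y)|\leq C_2(\rho+\delta)\qquad\text{for all }y\in M\cap B(x,r).
\end{equation}
Indeed, let $y'=f_{k,\infty}^{-1}(y)\in M_k$. By \eqref{e:move}, $|y'-y|\leq2\delta r$ and $|y-\sigma_k(y')|\leq2\rho\delta r$. In particular $\chi_k(y')=1$ and $|y'-x'|\leq3r$. The curvature bound $\kappa_k=2C_1\rho\delta/r$ gives $|(y'-x')\cdot e|\leq C\rho\delta r$ and $|V_k(y')-e|\leq C\rho\delta$. By \eqref{e:sigma},
\[
(y-x')\cdot e=\delta r\,\phi(y'/r)+O(\rho\delta r).
\]
Since $|\phi(y'/r)-\phi(y/r)|\leq2\delta$, this proves \eqref{e:height}. By \eqref{e:rho} and the smallness of $\eta$, the right side of \eqref{e:height} is at most $c_0/2$.

Suppose that $\Gamma\cap B(x,r)$ lies within $c_0\delta r/8$ of a line $\lambda$. Since $\diam\Gamma>2r$, a subpath of $\Gamma$ runs inside $B(x,r)$ from $x$ to the boundary of this ball. Its projection onto $\lambda$ contains a segment $I$ of length $r/2$, and each point of $I$ is within $c_0\delta r/8$ of $M\cap B(x,r)$. The function $\psi$ is $2/(\delta r)$-Lipschitz, so $|\psi|\leq3c_0/4$ on $I$. After rescaling by $r$, this contradicts Lemma \ref{l:profile}.

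If $Q$ is a dyadic cube of side $r_k$ that contains a point $x\in\Gamma$, then $B(x,r_k)\subseteq3Q$. We have thus shown that $\beta_\Gamma(3Q)\geq c_0\delta_k/8$. There are at least $c\diam\Gamma/r_k$ such cubes, because $\Gamma$ is connected. Theorem \ref{t:tst} and \eqref{e:block} now give
\[
\sH^1(\Gamma)\geq c\diam\Gamma\sum_{k_1\leq k<k_{q+1}}\delta_k^2\geq c\,q\tau\diam\Gamma,
\]
and $q\tau=\eta_mN$ by \eqref{e:parameters}.
\end{proof}

\subsection{Ruling out bi-Lipschitz charts}

\begin{proposition}\label{p:nochart}
For each $L\geq1$ there is $m_0=m_0(L,\eta,d)$ with the following property. If $m\in\sS$ and $m\geq m_0$, then there is no $L$-bi-Lipschitz map from a ball of radius $t_m/m$ in $\R^d$ into $M\cap B_m$.
\end{proposition}
\begin{proof}
Suppose that $F:D\to M\cap B_m$ is such a map. Let $I$ be a segment of length $a_0=t_m/m$ whose midpoint is the center of $D$. Put
\[
K=\frac N{20L^2},\qquad a_i=10Ls_i\quad\text{for }1\leq i\leq q .
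\]
For each $z\in Z_i$ such that $F^{-1}(B(z,5s_i))$ is nonempty, choose a point $p_z$ in this set, and let $P_i$ be the collection of these points. Then
\begin{equation}\label{e:preimage}
F^{-1}(B(z,5s_i))\subseteq\overline B(p_z,a_i).
\end{equation}
Distinct points of $P_i$ are at distance at least $(N-10)s_i/L\geq Ka_i$. Since $K\leq N$, \eqref{e:gaps} gives $a_i\leq K^{-d-2}a_{i-1}$ for $i\geq2$. It gives the same inequality for $i=1$ as soon as $N\geq10Lm$. For $m$ large in terms of $L$ and $d$, this last condition holds and $K\geq K_0$.

Let $\alpha$ be the path provided by Proposition \ref{p:avoid}. It lies in $D$, and \eqref{e:preimage} shows that $\Gamma=F(\alpha)$ is contained in $E_m$. Since $qK^{-d-1}=(20L^2)^{d+1}$, we have
\[
\sH^1(\Gamma)\leq La_0\exp\big(C(20L^2)^{d+1}\big),\qquad\diam\Gamma\geq\frac{a_0}{2L}>2s_1 .
\]
Lemma \ref{l:long} now implies
\[
c\,\eta_mN\leq2L^2\exp\big(C(20L^2)^{d+1}\big).
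\]
The right side does not depend on $m$, while $\eta_mN=2^{m+6}\eta$. This is a contradiction when $m$ is large.
\end{proof}

In both of the following proofs, we take $\eta$ so small that Proposition \ref{p:chordarc} gives $\gamma_M(r)\leq\epsilon$ for all $r$. Since $k(r)\to\infty$ as $r\to0$, the same proposition shows that $M$ is then a vanishing $\epsilon$-chord-arc surface.

\begin{proof}[Proof of Theorem \ref{t:A}]
Let $\sS$ consist of all positive integers, and let $B_m=B(0,1)$ for every $m$. We have just seen that (i) holds. If $r=2^{-l}$ and $k=k(r)$, then $uk\geq l$, so Proposition \ref{p:chordarc} gives $b\beta_M(x,2^{-l})\leq C\theta_{uk}\leq C\theta_l$. Running the construction with $\theta_l/C$ in place of $\theta_l$ gives (ii).

By \eqref{e:move}, $f(0)\in M\cap B(0,1)$. A bi-Lipschitz map from a ball of $\R^d$ into $M\cap B(0,1)$ would restrict, with the same constant, to a ball of radius $1/m$ for every large $m$. This is excluded by Proposition \ref{p:nochart}, which proves (iii).
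\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
We use the sequence $\theta_l=(l+1)^{-1/2}$.

For (i), let $\sS$ consist of all positive integers, and take $x_m=(2^{-m},0,\dots,0)$ and $t_m=2^{-m}/10$. The balls $2B_m$ are disjoint and accumulate only at $0$, and stage $m$ moves only points of $2B_m$. Thus $f(0)=0$, and $f$ is a local diffeomorphism away from $0$. It follows that $M\setminus\{0\}$ is smooth, so the square sum converges at each of its points. By \eqref{e:move} and \eqref{e:gaps}, $f$ moves the points of $2B_m$ by at most $4^{-m}t_m$. Hence $b\beta_M(0,2^{-l})\leq C4^{-l}$, and the sum converges at $0$ as well.

Suppose that $F$ is an $L$-bi-Lipschitz map from an open set $U\subseteq\R^d$ onto a neighborhood of $0$ in $M$. The points $y_m=f(x_m)\in M$ tend to $0$ and satisfy $|y_m-x_m|\leq t_m/2$. For large $m$, the ball of radius $t_m/m$ centered at $F^{-1}(y_m)$ lies in $U$, and $F$ maps it into $B(y_m,Lt_m/m)\subseteq B_m$. This contradicts Proposition \ref{p:nochart}.

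For (ii), fix $m\geq\max\{m_0(L,\eta,d),2L\}$, and take $\sS=\{m\}$ and $B_m=B(0,1)$. Only finitely many of the maps $\sigma_k$ differ from the identity, so $M$ is smooth, and it agrees with $\R^d$ outside $B(0,2)$. An $L$-bi-Lipschitz map $F$ from $\R^d$ onto $M$ would send the ball of radius $1/m$ centered at $F^{-1}(f(0))$ into $B(0,1)$. This again contradicts Proposition \ref{p:nochart}.
\end{proof}

\section{Further questions}

\begin{question}
For $d\geq3$, does every chord-arc surface with small constant have a quasisymmetric parameterization by $\R^d$?
\end{question}
The answer is yes for $d=2$ \cite{Sem91b}, so our surfaces in $\R^3$ are quasisymmetric images of the plane. The proof of Proposition \ref{p:nochart} does not apply to such maps, since it needs a Lipschitz bound to control the length of $F(\alpha)$.

\begin{question}
Suppose that a smooth $\epsilon$-chord-arc surface has curvature at most $\kappa$ and agrees with a plane outside the unit ball. How large can its least bi-Lipschitz constant be, as a function of $\kappa$?
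\end{question}
Theorem \ref{t:B} shows that there is no bound independent of $\kappa$. We do not know whether the worst case grows like a power of $\kappa$ or much more slowly.

\end{document}
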